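\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\rmi{{\rm i}}
\def\d{\mathbf{d}}
\def\eps{\varepsilon}
\def\cS{\mathcal{S}}
\def\cH{\mathcal{H}}
\def\id{\operatorname{id}}
\def\diag{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Non-integrability of $N$ point vortices]{Non-Integrability of the Dynamics of $N$ Point Vortices on the Sphere for All Circulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Point vortices, shape dynamics, non-integrability, holonomy}
\subjclass[2020]{37J30, 37F75, 70H07, 76B47}

\begin{document}

\begin{abstract}
We determine all the meromorphically integrable cases of the dynamics of $N$ point vortices on the sphere. For every $N\ge4$ and all nonzero circulations, each meromorphic first integral depends on the energy and the momentum, even if it is allowed to involve the logarithms of the mutual distances. The shape dynamics at a fixed momentum has no such integral besides the energy, so it is integrable only if $N\le3$, or if $N=4$ and the momentum vanishes. The main idea is to let the energy tend to infinity in the complex phase space, where the trajectories degenerate into chains of lines with explicit holonomy. No small circulation and no particular solution is needed. As applications, we prove non-integrability in the plane for all $N\ge4$ and all circulations other than $(a,b,-a,-b)$, and we rule out additional real-analytic integrals of the shape dynamics of four vortices when three circulations have the same sign.
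\end{abstract}

\maketitle

\section{Introduction}
\subsection{Point Vortices on the Sphere}
Let the unit vectors $x_1,\dots,x_N\in\R^3$ be the positions of point vortices with nonzero real circulations $\Gamma_1,\dots,\Gamma_N$, and let $s_{ij}=2-2x_i\cdot x_j$ be their squared distances. In a suitable unit of time, the vortices move according to
\begin{equation}\label{eq:vortex}
  \dot x_i=\sum_{j\ne i}\Gamma_j\frac{x_j\times x_i}{s_{ij}};
\end{equation}
see Bogomolov~\cite{Bo}. This is the Hamiltonian system defined by
\[
  \{F,G\}=\sum_i\frac{1}{\Gamma_i}\,x_i\cdot\left(\frac{\partial F}{\partial x_i}\times\frac{\partial G}{\partial x_i}\right),
  \qquad
  H=-\frac12\sum_{i<j}\Gamma_i\Gamma_j\log s_{ij}.
\]
Rotational symmetry gives the conserved momentum $J=\sum_i\Gamma_ix_i$.

\subsection{Shape Dynamics and Its Integrable Cases}
Fixing $J=\mu$ and dividing by the rotations that preserve $\mu$, one obtains the \emph{shape dynamics}. It has $N-2$ degrees of freedom if $\mu\ne0$, and $N-3$ if $\mu=0$. Borisov and Pavlov~\cite{BoPa} computed its Poisson bracket. Ohsawa~\cite{Oh} derived the bracket geometrically by lifting each vortex to $\C^2$, found a family of Casimirs, and suggested applying the resulting variables to the integrable cases.

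The known integrable cases are those with at most one degree of freedom: $N\le3$ (see Kidambi and Newton~\cite{KiNe}) and $N=4$ with $\mu=0$ (see Sakajo~\cite{Sa}). The planar problem has similar cases; see Aref~\cite{Ar} and Eckhardt~\cite{Ec}. We address the question whether this list is complete. More generally, is there any choice of circulations for which the vortices have a further invariant?

\subsection{Previous Results on Non-Integrability}
Ziglin~\cite{Zi80,Zi82a} proved non-integrability for three identical planar vortices and a fourth of zero or small circulation. Koiller and Carvalho~\cite{KoCa} treated two strong opposite vortices together with weak ones, and Castilla, Moauro, Negrini, and Oliva~\cite{CMNO} treated four positive vortices of which one is weak. Bagrets and Bagrets~\cite{BaBa} carried the method over to four vortices on the sphere. These works establish the splitting of real separatrices, but they perturb from a limit in which some circulations vanish. Aref and Pomphrey~\cite{ArPo} observed chaos numerically for four identical vortices; see also Sakajo and Yagasaki~\cite{SaYa} for chaotic motions near vortex rings on the sphere, and Modin and Viviani~\cite[Section~6]{MoVi} for a survey. To our knowledge, no result for arbitrary circulations is available for any $N\ge4$, and no proof has been given even for four identical vortices.

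In celestial mechanics, results for arbitrary masses come from the methods of Ziglin~\cite{Zi82b} and Morales-Ruiz and Ramis~\cite{MoRa}, which study the variational equation along an explicit complex solution. For vortices with general circulations, the only explicit solutions at hand are relative equilibria. Their variational equations have constant coefficients and give no obstruction.

\subsection{Main Results and Outline}
Our main result, Theorem~\ref{thm:main}, answers the question for meromorphic integrals. For all $N\ge4$ and all nonzero circulations, every first integral of \eqref{eq:vortex} that is meromorphic on the complex phase space depends on $H$ and $J$. Moreover, at each momentum $\mu$, every such integral of the shape dynamics depends on $H$. So the above list is complete, and there are no partially integrable cases either. The integrals may involve the functions $\log s_{ij}$, as $H$ does, and may have arbitrary singularities at collisions and at infinity.

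The proof has three steps.
\begin{enumerate}[\sf 1.]
\item In Section~\ref{sec:complex} we describe a complex vortex by two lines in $\C^2$. The collision set of a pair then splits into two hypersurfaces, each ruled by lines.
\item In Section~\ref{sec:holonomy} we show that, as the energy tends to infinity, the trajectories follow these lines and can switch from one to another. We compute two return maps. The first is close to the identity and is generated by an explicit function $K$. The second converges to an explicit twist map $T$.
\item In Section~\ref{sec:main} we conjugate the first map by the powers of the second. A commutator argument shows that the resulting maps have no common nonconstant invariant.
\end{enumerate}

Section~\ref{sec:applications} gives two applications. Theorem~\ref{thm:plane} covers the planar problem for all $N\ge5$, and for $N=4$ unless the circulations are $(a,b,-a,-b)$. Theorem~\ref{thm:real} concerns the real phase space: four vortices, three of which have the same sign, have no additional real-analytic integral of their shape dynamics. This includes four identical vortices, on the sphere and in the plane.

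\section{Complexified Vortex Dynamics}\label{sec:complex}
We first introduce coordinates in which the squared distances factorize. They are a complex version of the lift to $\C^2$ used by Vankerschaver and Leok~\cite{VaLe} and Ohsawa~\cite{Oh}.

\subsection{Complex Phase Space}
Extend the dot and cross products bilinearly to $\C^3$, and set
\[
  M=\{x\in(\C^3)^N\mid x_i\cdot x_i=1,\ s_{ij}\ne0\text{ for }i\ne j\},
  \qquad M_\mu=M\cap J^{-1}(\mu).
\]
We call a function on $M$ or $M_\mu$ \emph{admissible} if it is meromorphic on the smallest connected covering on which all the $\log s_{ij}$ are single-valued. Examples are $H$, the components of $J$, and all meromorphic functions of the $x_i$ and the $\log s_{ij}$.

Identify $\C^3$ with the traceless $2\times2$ matrices, so that $x\cdot x'=\frac12\operatorname{tr}(xx')$ and rotations act by conjugation. Then $x_i$ has eigenvalues $1$ and $-1$. Let $z_i,y_i\in\C\cup\{\infty\}$ be the corresponding eigenlines, where $z$ stands for the line through $(z,1)$. A direct computation gives
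\begin{equation}\label{eq:s}
  x_i=\frac1{z_i-y_i}\begin{bmatrix}z_i+y_i&-2z_iy_i\\2&-z_i-y_i\end{bmatrix},
  \qquad
  s_{ij}=\frac{4(z_i-z_j)(y_i-y_j)}{(z_i-y_i)(z_j-y_j)}.
\end{equation}
Hence $\{s_{ij}=0\}$ is the union of $Z_{ij}=\{z_i=z_j\}$ and $Y_{ij}=\{y_i=y_j\}$.

For fixed $z_i$, the matrix $x_i$ ranges over an affine line, directed by the nilpotent matrices with kernel $z_i$. Three distinct such directions span $\C^3$. Therefore $J$ is a submersion on $M$, and $M_\mu$ is the complement of an analytic set in an affine bundle over the space of distinct $z_1,\dots,z_N$. In particular, $M_\mu$ is a connected manifold.

\subsection{Decompositions of a Vector}
Suppose that $B=\diag(D,-D)$ is written as $A+A'$, with $A\cdot A=\gamma^2$ and $A'\cdot A'=\gamma'^2$, where $\gamma,\gamma'$ are real and $|D|$ is large. Put $\sigma=\gamma+\gamma'$ and $d=\gamma-\gamma'$. The upper left entry of $A$ is $(D^2+\sigma d)/(2D)$. So the decomposition is determined by the upper right entry $\beta$ of $A$, provided that $\beta\ne0$. The eigenlines $z,y$ of $A$ for $\gamma,-\gamma$ and the eigenlines $z',y'$ of $A'$ for $\gamma',-\gamma'$ are
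\begin{equation}\label{eq:lines}
\begin{aligned}
  z&=\frac{-2D\beta}{(D-\sigma)(D-d)},&\qquad y&=\frac{-2D\beta}{(D+\sigma)(D+d)},\\
  z'&=\frac{2D\beta}{(D-\sigma)(D+d)},& y'&=\frac{2D\beta}{(D+\sigma)(D-d)}.
\end{aligned}
\end{equation}
These numbers are nonzero and distinct, except that $z=y$ if $\gamma=0$ and $z'=y'$ if $\gamma'=0$. Rotating $A$ and $A'$ about $B$ multiplies them, and $\beta$, by a common factor. This rotation is the Hamiltonian flow of $B\cdot B$, i.e., a bending flow in the sense of Kapovich and Millson~\cite{KaMi}.

\subsection{The Merged System}
From now on $N\ge4$, $\mu\in\R^3$, and $(N,\mu)\ne(4,0)$. We label the vortices so that $\Gamma_1\Gamma_3>0$. If $N\ge5$, we also arrange that $\Gamma_1,\Gamma_2,\Gamma_3$ have the same sign and $|\Gamma_3|\le|\Gamma_1|$. Set
\[
  \Gamma_0=\Gamma_1+\Gamma_2,\qquad
  m_{ij}=\frac{\Gamma_i\Gamma_j}{\Gamma_1\Gamma_2},\qquad
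  \cH=-\frac{2H}{\Gamma_1\Gamma_2}=\sum_{1\le i<j\le N}m_{ij}\log s_{ij}.
\]
Then $m_{12}=1$ and $m_{23}>0$. A pair $(i,j)$ is \emph{neutral} if $\Gamma_i+\Gamma_j=0$. For $N\ge5$, neither $(1,2)$ nor $(2,3)$ is neutral, and $|\Gamma_0|>|\Gamma_3|$.

On $Z_{12}$ and $Y_{12}$, the vector $A=\Gamma_1x_1+\Gamma_2x_2$ satisfies $A\cdot A=\Gamma_0^2$. This leads to the \emph{merged phase space}
\[
  P=\{(A,x_3,\dots,x_N)\mid A\ne0,\ A\cdot A=\Gamma_0^2,\ x_l\cdot x_l=1\},
\]
which is symplectic as a product of coadjoint orbits. If $\Gamma_0\ne0$, we regard $x_0=A/\Gamma_0$ as a vortex with circulation $\Gamma_0$.

Rotate a point of $P$ so that $B=A+\Gamma_3x_3$ equals $\diag(D,-D)$ and $\beta=1$. In this frame,
\[
  \eta=(D,z_4,y_4,\dots,z_N,y_N)
\]
are local coordinates on the space $\bar\cS$ of merged shapes. Let $\cS\subset\bar\cS$ be the symplectic leaf with momentum $\mu$. It is defined by $J\cdot J=\mu\cdot\mu$ if $\mu\ne0$, and by $J=0$ if $\mu=0$. We write $\zeta\cdot\eta$ for the shape obtained by multiplying all $z_l,y_l$ with $l\ge4$ by $\zeta$. This operation preserves $\cS$.

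The two objects that will govern the holonomy are the function
\begin{equation}\label{eq:K}
  K=\prod_{(i,j)\ne(1,2)}s_{ij}^{-m_{ij}}\Big|_{x_1=x_2=x_0}\quad\text{if }\Gamma_0\ne0,
  \qquad
  K=s_{34}^{-m_{34}/2}\quad\text{if }\Gamma_0=0,
\end{equation}
where the product is over $1\le i<j\le N$, and the map
\begin{equation}\label{eq:T}
  T(\eta)=\rho(D)\cdot\eta,\qquad \rho(D)=\frac{(D-d)(D+d')}{(D+d)(D-d')},
\end{equation}
where $d=\Gamma_1+\Gamma_2-\Gamma_3$ and $d'=\Gamma_1-\Gamma_2-\Gamma_3$. On $P$, we let $T$ rotate $A$ and $x_3$ about $B$ and fix the other vortices. It is the time-one map of a function of $D$, and so it is symplectic.

Since $\rho=1-4\Gamma_2/D+O(D^{-2})$, we may fix a real $D_0$ with the sign of $\Gamma_2$ and with $|D_0|$ large, so that $\rho_0=\rho(D_0)\in(0,1)$ and $\rho'(D_0)\ne0$.

\begin{lemma}\label{lem:base}
There is a point $\eta_*\in\cS$ with $D=D_0$ at which $\d D|_{\cS}\ne0$ and the numbers $z_l,y_l$ $(l\ge4)$ are real, nonzero, and distinct. If $\dim\cS>2$, their ratios can be made to avoid any given finite set. We have $\dim\cS=2$ exactly when $N=4$ or $(N,\mu)=(5,0)$.
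\end{lemma}
\begin{proof}
Let $v_1,\dots,v_r$ be the vectors $\Gamma_4x_4,\dots,\Gamma_Nx_N$, followed by $-J$ if $\mu\ne0$. Then $r\ge2$, and $\cS$ is described by the conditions that each $v_j$ has prescribed nonzero real eigenvalues and $\sum v_j=-B$. Choose generic real matrices $v_1,\dots,v_{r-2}$ with these eigenvalues in a bounded set. Then $W=-B-v_1-\dots-v_{r-2}$ has large real eigenvalues. Apply \eqref{eq:lines} in an eigenbasis of $W$. We obtain real decompositions $W=v_{r-1}+v_r$ with four distinct eigenlines, all of which move under the rotations about $W$. Thus $D,v_1,\dots,v_{r-2}$ and the rotation parameter give real coordinates on $\cS$, and $\dim\cS=2r-2$. This proves the lemma for $r=2$.

If $r\ge3$, then $W$ is not diagonal. Hence the M\"obius transformations induced by the rotations about $W$ do not all commute with $z\mapsto cz$, for any $c\ne0,1$. So the ratio of two moving eigenlines is not constant, and neither is the ratio of a moving one and a fixed one. A generic rotation parameter gives the desired point.
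\end{proof}

These properties are preserved when $\eta_*$ is replaced by $\zeta\cdot\eta_*$ with $\zeta>0$. We shall do so once, with $\zeta$ small. We call $\{\zeta\cdot\eta_*\mid0<\zeta\le1\}$ \emph{the ray}. It is mapped into itself by $T$.

\section{Holonomy near the Collision Set}\label{sec:holonomy}
In complex time, the trajectories of \eqref{eq:vortex} are Riemann surfaces. They are the characteristics of the hypersurfaces $\cH=\log\eps$. By following them along a continuous family of paths from one transversal to another, we obtain a holomorphic map, called a \emph{holonomy map}. In this section $\eps\to0$ with $\Im\log\eps$ bounded.

\subsection{Lines and Corners}
The flow of $s_{ij}$ rotates $x_i$ and $x_j$ about $\Gamma_ix_i+\Gamma_jx_j$. Hence the characteristics of $Z_{ij}$ and $Y_{ij}$ are the affine lines on which this vector and all the other vortices are constant.

Suppose that $m_{ij}>0$. Take a compact path in such a line that meets no other collision hypersurface, and choose continuous branches of the other logarithms along it. Near the path, the energy level has the form $s_{ij}=\eps^{1/m_{ij}}k(x)$ with $k$ holomorphic. It converges to $Z_{ij}$ or $Y_{ij}$, so the trajectories converge to the lines, and they follow the path in time $o(1)$. The next lemma allows us to change lines.

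\begin{lemma}\label{lem:corner}
Let $p,q,h$ be holomorphic near a point $o$ of a complex symplectic manifold, with $p(o)=q(o)=0$ and $\{p,q\}(o)\ne0$. Let $\cH=m\log p+m'\log q+h$ with $m,m'>0$, and fix a small $r>0$. Consider the trajectories near $o$ with $\cH=\log\eps$ that start close to $\{p=0,\ q=r\}$, with the principal value of $\log q$. They can be continued, in time $o(1)$, to points close to $\{q=0,\ p=r\}$, with the principal value of $\log p$. In the limit, they follow a characteristic of $\{p=0\}$ up to $\{p=q=0\}$, and then a characteristic of $\{q=0\}$.
\end{lemma}
\begin{proof}
Take coordinates $\xi$ on $\{p=q=0\}$. Extend them to each of $\{p=0\}$ and $\{q=0\}$ so that they are constant on the characteristics, and then holomorphically to a neighborhood of $o$. Then $\{\xi,p\}$ is divisible by $p$, and $\{\xi,q\}$ by $q$. With $w=q-p$, the flow of $\cH$ therefore satisfies
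\[
  \dot\xi=O(1),\qquad \dot w=-\{p,q\}\left(\frac mp+\frac{m'}q\right)+O(1).
\]
Multiply $p$ by a constant of modulus one, and shift $\log p$ accordingly, so that $\log\eps-h(o)$ becomes real. In a small neighborhood of $o$, the energy relation then gives
\[
  |m\arg p+m'\arg q|<\tfrac\pi4\min(m,m'),\qquad \min(|p|,|q|)=o(1).
\]
Use $w$ as the independent variable, and let it decrease through real values from $r$ to $-r$. Since $\Im p=\Im q$, the two arguments have the same sign as long as they lie in $(-\pi,\pi)$. Hence both remain in $(-\pi/4,\pi/4)$. It follows that $|m/p+m'/q|\to\infty$ uniformly, so $dt/dw=o(1)$. Thus $\xi$ changes by $o(1)$, and the trajectory stays in the neighborhood. It ends close to $\{q=0,\ p=r\}$. Finally, we follow the characteristic of $\{q=0\}$ along $|p|=r$ to undo the rotation of $p$.
\end{proof}

Other choices of the branches only shift $\log\eps$ by an imaginary constant.

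If $(i,j)$ is not neutral, the lemma applies at $x_i=x_j$ with $p=z_i-z_j$ and $q=y_i-y_j$, because $\{p,q\}$ is there a nonzero multiple of $1/\Gamma_i+1/\Gamma_j$. So a trajectory can pass between the lines in $Z_{ij}$ and $Y_{ij}$ that have the same $\Gamma_ix_i+\Gamma_jx_j$ and the same other vortices. For a neutral pair these two lines meet at infinity. We show in Appendix~\ref{app:neutral} that the passage is possible in that case too.

\subsection{Two Return Maps}
On the lines in $Z_{12}$ under consideration, $x_2\cdot x_3$ is an affine coordinate. Fix a generic constant $u_0$, and define a transversal near $Z_{12}$ by
\[
  \Sigma_\eps=\{s_{12}=\eps k,\ x_2\cdot x_3=u_0\},\qquad k=\prod_{(i,j)\ne(1,2)}s_{ij}^{-m_{ij}},
\]
with branches of the logarithms that are continuous along the ray.

To a configuration near $Z_{12}$, assign the point $\pi(x)\in P$ that has the same $B=\Gamma_1x_1+\Gamma_2x_2+\Gamma_3x_3$, the same $x_4,\dots,x_N$, and the same entry $\beta$ as $\Gamma_1x_1+\Gamma_2x_2$. The map $\pi$ commutes with rotations, preserves $J$, and is invariant under the flow of $s_{12}$. For small $\eps$, it identifies $\Sigma_\eps$ with an open subset of $P$. Holonomy maps between these transversals commute with rotations and preserve $J$, so they induce maps on $\cS$.

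Write $\hat\eps=\eps$ if $\Gamma_0\ne0$ and $\hat\eps=\eps^{1/2}$ if $\Gamma_0=0$. Let $X_f$ denote the Hamiltonian vector field of $f$.

\begin{proposition}\label{prop:holonomy}
There are constants $b\ne0$ and $\lambda$, with $|\lambda|=1$, such that the following hold uniformly for shapes in a neighborhood of any compact segment of the ray.
\begin{enumerate}[\rm(i)]
\item There is a holonomy map $c_\eps\colon\Sigma_\eps\to\Sigma_\eps$ with $c_\eps=\id+\hat\eps\,bX_K+o(\hat\eps)$. Its paths return every $\log s_{ij}$ to the initial branch.
\item There is a holonomy map $T_\eps\colon\Sigma_\eps\to\Sigma_{\lambda\eps}$ that converges to $T$.
\end{enumerate}
\end{proposition}
\begin{proof}
We describe limiting paths of $(x_1,x_2,x_3)$, starting from $D=D_0$ and $\beta=1$. By \eqref{eq:lines}, no eigenline of these vortices equals $0$ at the points where we change lines. On each line, we avoid the finitely many points where an eigenline equals $0$ or where an unintended collision among the three vortices occurs. Having chosen the paths, we rescale $\eta_*$ so that all $z_l,y_l$ with $l\ge4$ are close to $0$. Then these vortices cause no collisions, and the same paths serve for the whole ray.

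(i) Let $\Gamma_0\ne0$; the other case is in Appendix~\ref{app:neutral}. Multiplied by $s_{12}$, the vector field \eqref{eq:vortex} becomes $V_0+s_{12}V_1$. Here $V_0$ rotates $x_1,x_2$ with angular velocity $\Gamma_1x_1+\Gamma_2x_2$, and $V_1$ is holomorphic near $x_1=x_2$. On the line in $Z_{12}$, the small circles about the point $x_1=x_2$ are orbits of $V_0$ with period $2\pi/|\Gamma_0|$. Move along the line to such a circle, go around it once, and come back.

Since $\pi_*V_0=0$, the change of $\pi$ around the circle is $\eps\oint k\,\pi_*V_1\,d\tau+O(\eps^2)$, where $\tau$ is the new time. The integrand is holomorphic on the enclosed disc, so its mean is its value at the center. There $k=K$, and $\pi_*V_1$ is the vector field of the vortices $x_0,x_3,\dots,x_N$. Their Hamiltonian is a nonzero multiple of $\log K$, and $KX_{\log K}=X_K$. The passages to and from the circle conjugate this map by $\id+o(1)$, which preserves the expansion by the Cauchy estimates. Finally, no factor of $k$ vanishes on the disc and $s_{12}=\eps k$, so the logarithms return to their branches.

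(ii) We follow the chain of lines
\[
  Z_{12}\longrightarrow Y_{23}\longrightarrow Z_{23}\longrightarrow Y_{12}\longrightarrow Z_{12},
\]
along which $B,x_4,\dots,x_N$ are constant. On $Z_{12}$ and $Y_{12}$, the decomposition $B=A+\Gamma_3x_3$ is constant; its parameter in \eqref{eq:lines} is the number $d$ of \eqref{eq:T}. On $Y_{23}$ and $Z_{23}$, the decomposition $B=\Gamma_1x_1+(\Gamma_2x_2+\Gamma_3x_3)$ is constant; its parameter is $d'$. The second and fourth arrows are the passages described after Lemma~\ref{lem:corner}, and they preserve these decompositions.

For the first arrow, move along the line in $Z_{12}$ until $y_2=y_3$. The first summands of the two decompositions then have the same eigenline $z=z_1$. By \eqref{eq:lines}, the entry $\beta'$ of the second decomposition satisfies
\[
  \frac{\beta'}{D-d'}=\frac{\beta}{D-d}.
\]
The same formulas give $z_1\ne z_3$ and $y_1\ne y_3$, so $s_{13}\ne0$. Moreover, $\{s_{12},s_{23}\}$ is a nonzero multiple of $x_1\cdot(x_2\times x_3)$, whose square is the Gram determinant $-(x_1\cdot x_3-1)^2\ne0$. Thus Lemma~\ref{lem:corner} applies with $p=s_{12}$ and $q=s_{23}$.

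For the third arrow, move along the line in $Z_{23}$ until $y_2=y_1$. The lemma applies for the same reason. This time the first summands share the eigenline $y=y_1$, so the new entry $\beta''$ of $A$ satisfies
\[
  \frac{\beta''}{D+d}=\frac{\beta'}{D+d'}.
\]
Hence $\beta''=\beta/\rho(D)$. Returning to the frame in which this entry is $1$ multiplies the other eigenlines by $\rho(D)$. The limit of the holonomy is therefore $T$.

Along the chain, each $\log s_{ij}$ with $(i,j)\ne(1,2)$ changes its branch by a multiple of $2\pi\rmi$. This multiple does not depend on $\eps$, by Lemma~\ref{lem:corner} and Appendix~\ref{app:neutral}. By continuity, it does not depend on the point of the ray. Since $\cH$ is conserved and the $m_{ij}$ are real, we arrive on $s_{12}=\lambda\eps k$ with a constant $\lambda$ of modulus one.
\end{proof}

Now apply (ii) $n$ times, then (i), and then go back along the $n$ chains. We obtain maps of $\Sigma_\eps$, defined near $\eta_*$, of the form
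\begin{equation}\label{eq:cn}
  c_{n,\eps}=\id+\hat\eps\,bX_{K_n}+o(\hat\eps),\qquad K_n=\hat\lambda^nK\circ T^n,\qquad n\ge0.
\end{equation}
Here $\hat\lambda$ is $\lambda$ or a square root of it, according as $\hat\eps$ is $\eps$ or $\eps^{1/2}$. The paths of $c_{n,\eps}$ return all the logarithms to their branches. Therefore \emph{each branch of an admissible first integral is invariant under $c_{n,\eps}$}. We shall use only finitely many values of $n$.

\section{Non-Integrability}\label{sec:main}
\subsection{Invariants of Maps Close to the Identity}
A first integral need not have a limit as $\eps\to0$, so we cannot simply replace the maps \eqref{eq:cn} by vector fields. The following criterion works at a fixed small $\eps$. Its proof uses iterated commutators, a device that goes back to Zassenhaus and was developed for analytic maps by Ghys~\cite{Gh}; see also Loray and Rebelo~\cite{LoRe}.

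\begin{proposition}\label{prop:criterion}
Let $U\subset\C^n$ be a ball, and let $g_j=\id+\eps X_j+o(\eps)$, $j=0,\dots,n$, be holomorphic maps on $U$, with uniform error terms. Suppose that, at some $a\in U$, we have $X_0(a)=0$, the matrix $DX_0(a)$ is invertible, and $X_1(a),\dots,X_n(a)$ form a basis. Then, for small $\eps\ne0$, the map $g_0$ has a fixed point $a_\eps\to a$, and no proper analytic subset of $U$ that is invariant under all the $g_j$ contains $a_\eps$. In particular, every invariant meromorphic function on $U$ is constant.
\end{proposition}
\begin{proof}
See Appendix~\ref{app:criterion}.
\end{proof}

\subsection{The Functions $K_n$}
\begin{lemma}\label{lem:jets}
The differentials $\d K_n(\eta_*)$ span the cotangent space of $\cS$. Some finite real linear combination of the $K_n$ has a nondegenerate critical point on $\cS$ at $\eta_*$.
\end{lemma}
\begin{proof}
Dividing by a constant, we may assume that $K>0$ on the ray. In real coordinates on $\cS$, let $j(f)$ be the pair formed by the differential and the Hessian of $f$ at $\eta_*$. Let $V$ be the complex span of the $j(K_n)$.

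\emph{Step 1: Description of $V$.} Put $\vartheta=\log(\rho(D)/\rho_0)$ and
\[
  R(t,\zeta)=j\left(\eta\mapsto\frac{K(\zeta e^{t\vartheta(\eta)}\cdot\eta)}{K(\zeta\cdot\eta_*)}\right).
\]
Since $K$ is a product of real powers of rational functions, $R$ is polynomial in $t$ and rational in $\zeta$, with real coefficients. Also $j(K_n)$ is a positive multiple of $\hat\lambda^nR(n,\rho_0^n)$. If $\ell$ is a complex linear form with $\ell\circ R\not\equiv0$, then
\begin{equation}\label{eq:asympt}
  \ell(R(n,\rho_0^n))\sim c\,n^k\rho_0^{ln}\qquad(n\to\infty)
\end{equation}
for some $c\ne0$ and some integers $k,l$. Hence $V$ is the span of all the values of $R$. So $V$ contains the coefficients of $R$ in $t$ and its Laurent coefficients in $\zeta$, and it is the complexification of its real part $V_\R$.

The \emph{real} span of the $j(K_n)$ contains $V_\R$. This is clear if $\hat\lambda=\pm1$. Otherwise $\Re(c\hat\lambda^n)$ does not tend to zero for any $c\ne0$. By \eqref{eq:asympt}, no nonzero real linear form on $V$ then annihilates all the $j(K_n)$, and the real span is $V$.

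It remains to show that the first components of the elements of $V$ fill the cotangent space, and that $V$ contains a pair $(0,Q)$ with $Q$ nondegenerate. Indeed, there is then such a pair in $V_\R$ as well.

Let $\varphi(\theta)=K(e^\theta\cdot\eta_*)$. The coefficient of $t$ in $R(t,e^\theta)$ has first component $(\varphi'/\varphi)\,\d\vartheta$. The coefficient of $t^2$ is $(0,(\varphi''/\varphi)(\d\vartheta)^2)$. Thus, once we know that $\varphi''\not\equiv0$, the form $\d D$ is a first component, and $(0,(\d D)^2)\in V$.

\emph{Step 2: The case $\dim\cS>2$.} Here $N\ge5$. By \eqref{eq:s}, $K(\zeta\cdot\eta)$ is the product of a function of $\eta$, a power of $\zeta$, and
\[
  \prod_{l\ge4}\ \prod_{i=0,3}\left[\Bigl(\zeta-\frac{z_i}{z_l}\Bigr)\Bigl(\zeta-\frac{y_i}{y_l}\Bigr)\right]^{-m_{il}},
\]
where $z_0,y_0,z_3,y_3$ are the functions of $D$ given by \eqref{eq:lines}. By Lemma~\ref{lem:base}, we may assume that the singular values of $\zeta$ are distinct at $\eta_*$. A factor $(\zeta-f(\eta))^e$ gives $R(0,\zeta)$ a pole at $f(\eta_*)$. Its residue has first component $-e\,\d f$, and the coefficient of the double pole is $(0,e(e-1)(\d f)^2)$.

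For each $l$, the exponents $-m_{0l}$ and $-m_{3l}$ are nonzero and different. Choose $i\in\{0,3\}$ with $-m_{il}\ne1$. For $f=z_i/z_l$ and $f=y_i/y_l$, we find that $\d f$ is a first component and $(0,(\d f)^2)\in V$. We also see that $\varphi''\not\equiv0$. These functions $f$, together with $D$, are coordinates on $\bar\cS$, so some of them are coordinates on $\cS$. The sum of the squares of their differentials is the required $Q$.

\emph{Step 3: The case $\dim\cS=2$.} Now $(D,\theta)$ are coordinates on $\cS$. We first show that $\varphi$ is not constant. Along the orbit $e^\theta\cdot\eta_*$, the nonconstant factors of $K$ are the powers of $s_{il}$ with $i\in\{0,3\}$ and $l\ge4$. Each such $s_{il}$ has the form $c_0+c_1e^\theta+c_2e^{-\theta}$ with $c_1c_2\ne0$. If $\Gamma_0=0$, there is only one factor and we are done. Otherwise
\[
  \Gamma_0s_{0l}+\Gamma_3s_{3l}=2(\Gamma_0+\Gamma_3-B\cdot x_l)
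\]
is constant on the orbit. It is nonzero, because $\Gamma_lB\cdot x_l=-D_0^2/2+O(1)$. Hence $s_{0l}$ and $s_{3l}$ have no common zero, which settles $N=4$. For $(N,\mu)=(5,0)$, the sums
\[
  \Gamma_4s_{i4}+\Gamma_5s_{i5}=2(\Gamma_4+\Gamma_5+B\cdot x_i),\qquad i=0,3,
\]
are likewise nonzero constants. So the four factors are affine functions of one another, and $s_{04}$ can cancel only against $s_{35}$, and $s_{05}$ only against $s_{34}$. A constant $\varphi$ would require $\Gamma_0\Gamma_4=-\Gamma_3\Gamma_5$ and $\Gamma_0\Gamma_5=-\Gamma_3\Gamma_4$. This contradicts $|\Gamma_0|>|\Gamma_3|$.

The form of the factors also shows that $\varphi'/\varphi$ is rational in $e^\theta$ and has opposite limits as $\theta\to\pm\infty$. No nonconstant real function $c_0+c_1\theta$ or $c_0+c_1e^{\alpha\theta}$ has these properties. Therefore $\varphi'$ and $\varphi''$ are linearly independent. It follows that the first components fill the cotangent space. It also follows that $V$ contains a jet with vanishing $\theta$-derivative and nonzero second $\theta$-derivative. We remove its $D$-derivative by subtracting a multiple of a coefficient of $t$; such a coefficient has no pure $\theta$-derivatives, since $\vartheta=0$ on the orbit. This gives $(0,Q)\in V$ with $Q(\partial_\theta,\partial_\theta)\ne0$. Adding a suitable multiple of $(\d D)^2$ makes $Q$ nondegenerate.
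\end{proof}

\subsection{First Integrals of the Vortex Dynamics}
We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $N\ge4$, and let $\Gamma_1,\dots,\Gamma_N$ be arbitrary nonzero real numbers.
\begin{enumerate}[\rm(i)]
\item Let $\mu\in\R^3$ with $(N,\mu)\ne(4,0)$. Every admissible first integral $F$ of \eqref{eq:vortex} on $M_\mu$ that is invariant under the rotations fixing $\mu$ satisfies $\d F\wedge\d H=0$.
\item Every admissible first integral $F$ of \eqref{eq:vortex} on $M$ satisfies
\[
  \d F\wedge\d H\wedge\d J_1\wedge\d J_2\wedge\d J_3=0.
\]
\end{enumerate}
Consequently, the shape dynamics is Liouville integrable by admissible functions only in the known cases $N\le3$ and $(N,\mu)=(4,0)$.
\end{theorem}
\begin{proof}
(i) A nondegenerate critical point persists under perturbation. So we may make the coefficients in Lemma~\ref{lem:jets} rational, and then clear denominators. We obtain $L=\sum t_nK_n$, with integers $t_n$, having a nondegenerate critical point $a\in\cS$ as close to $\eta_*$ as we wish. Let $g_0$ be the composition of the maps $c_{n,\eps}^{\,t_n}$, so that $g_0=\id+\hat\eps\,bX_L+o(\hat\eps)$. For the other $g_j$, take maps $c_{n,\eps}$ whose generators form a basis at $a$. By Proposition~\ref{prop:criterion}, a branch of $F$ is constant on an open part of $\Sigma_\eps\cap M_\mu$ for every small $\eps>0$, apart from the discrete set of $\eps$ for which this part consists of poles. As $F$ is a first integral, it is constant on an open part of each of these energy hypersurfaces. Thus the meromorphic form $\d F\wedge\d H$ vanishes on uncountably many hypersurfaces. It vanishes identically because the covering of $M_\mu$ is connected.

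(ii) It suffices to show, for almost every $\mu\in\R^3\setminus\{0\}$, that the restriction of $F$ to $M_\mu$ is invariant under the group $\C^*$ of rotations about $\mu$. Indeed, (i) then shows that the form in (ii) vanishes over these $\mu$, hence everywhere.

The residue argument of Lemma~\ref{lem:jets}, applied to first derivatives on $\bar\cS$, shows that the $\d K_n(\eta_*)$ span the cotangent space of $\bar\cS$. For $N=4$ this requires $z_3/z_4\ne y_3/y_4$, which by \eqref{eq:s} means $B\cdot x_3\ne B\cdot x_4$. Since
\[
  2\Gamma_3B\cdot x_3=D_0^2+\Gamma_3^2-\Gamma_0^2,\qquad 2\Gamma_4B\cdot x_4=\mu\cdot\mu-D_0^2-\Gamma_4^2,
\]
this holds for large $|D_0|$, except for at most one value of $|\mu|$. By Step~1, some real combination of the $K_n$ then has differential $\d(J\cdot J)$ at $\eta_*$. Add a generic multiple of the combination from Lemma~\ref{lem:jets}, and approximate as before. We obtain $L$ as in (i) such that, in addition, $\d L(a)$ is a nonzero multiple of $\d(J\cdot J)$ on $\bar\cS$.

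Write the relevant part of $\Sigma_\eps\cap M_\mu$ as $U\times\C^*$, with a ball $U\subset\cS$ around $a$. The flow of $J\cdot J$ is the rotation about $\mu$. So $g_0$ acts on the fiber over $a_\eps$ as multiplication by
\[
  \omega=1+b'\hat\eps+o(\hat\eps),\qquad b'\ne0.
\]
For each small value of $|\eps|$, we can choose $\arg\eps$ so that $|\omega|=1$. Since $\omega$ is a nonconstant holomorphic function of $\log\eps$, it is a root of unity for only countably many of these $\eps$. Take any of the others for which $F$ is meromorphic on $U\times\C^*$.

Let $Z\subset U$ be the set of points whose fiber lies in a level hypersurface of $F$. It is invariant under the $g_j$. It is analytic, because for $F=F_1/F_2$ in lowest terms it is defined by the vanishing of the Wronskian of $F_1$ and $F_2$ along the fiber. It contains $a_\eps$, because a nonempty analytic subset of $\C^*$ that is invariant under an irrational rotation is all of $\C^*$. Proposition~\ref{prop:criterion} gives $Z=U$. Thus the derivative of $F$ along the rotation vanishes on open parts of uncountably many energy hypersurfaces, and hence on $M_\mu$.
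\end{proof}

\section{Applications}\label{sec:applications}
\subsection{Point Vortices in the Plane}
Let $z_j\in\C$ be the positions of planar vortices, and treat $y_j=\bar z_j$ as independent variables. The equations are
\begin{equation}\label{eq:plane}
  \dot z_j=\rmi\sum_{k\ne j}\frac{\Gamma_k}{y_j-y_k},\qquad
  \dot y_j=-\rmi\sum_{k\ne j}\frac{\Gamma_k}{z_j-z_k}.
\end{equation}
We define $H$ and admissible functions as before, now with $s_{jk}=(z_j-z_k)(y_j-y_k)$. The shape dynamics has the Casimir $C=\sum_{j<k}\Gamma_j\Gamma_ks_{jk}$.

\begin{theorem}\label{thm:plane}
Let $N\ge4$ and let the circulations be nonzero. If $N=4$, assume that they are not a permutation of $(a,b,-a,-b)$. Then every admissible first integral $F$ of \eqref{eq:plane} that is invariant under translations and rotations satisfies $\d F\wedge\d H\wedge\d C=0$.
\end{theorem}
\begin{proof}
We can label the vortices so that $\Gamma_1\Gamma_3>0$ and
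\begin{equation}\label{eq:kappa}
  \kappa=\frac{(\Gamma_1+\Gamma_2)(\Gamma_2+\Gamma_3)}{\Gamma_1\Gamma_3}>0.
\end{equation}
This is clear if three circulations have the same sign. Otherwise there are two of each sign. If the smallest modulus occurs with only one sign, take it for $\Gamma_2$. If not, the circulations are $\pm(a,b,-a,-c)$ with $0<a\le b<c$, and we take the last one for $\Gamma_2$. In all cases, neither $(1,2)$ nor $(2,3)$ is neutral. Exchanging $1$ and $3$ if necessary, we also have $\Gamma_0\ne\Gamma_3$.

Merge vortices $1$ and $2$ at their center of vorticity $(z_0,y_0)$, and put $u=z_0-z_3$ and $v=y_0-y_3$. Suppose first that $\sigma=\Gamma_1+\Gamma_2+\Gamma_3\ne0$, which is equivalent to $\kappa\ne1$. Place the center of vorticity of the first three vortices at the origin. The quotients $z_l/u$ and $y_l/v$ with $l\ge4$ are coordinates at a generic point of each symplectic leaf $C=\text{const}\ne0$ of the merged system. They play the role of $\pi$.

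Lemma~\ref{lem:corner} applies at all four corners of the chain in Proposition~\ref{prop:holonomy}, and the proof of that proposition carries over with the same $K$. Only the limit map has to be recomputed. At the first corner, $z_1=z_0=\Gamma_3u/\sigma$. At the third, $z_2=z_3=-\Gamma_1z_1/(\Gamma_2+\Gamma_3)$. The new value of $u$ is therefore $-\sigma z_3/\Gamma_0=u/\kappa$. In the same way, $v$ becomes $\kappa v$. So
\begin{equation}\label{eq:Tplane}
  T\colon(z_l/u,\ y_l/v)\longmapsto(\kappa z_l/u,\ \kappa^{-1}y_l/v).
\end{equation}
Start from a generic real point. Far along the corresponding ray, each coordinate is close to $0$ or $\infty$, and the paths of the first three vortices avoid these values. Steps~1 and~2 of Lemma~\ref{lem:jets} now apply with $\vartheta=0$ and without the variable $D$. Indeed, the singular values of $\zeta$ are distinct, they are constant multiples of the coordinates or of their reciprocals, and $m_{0l}\ne m_{3l}$.

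If $\sigma=0$, we use the coordinates $(z_l-z_3)/u$ and $(y_l-y_3)/v$. Now $u$ and $v$ are conserved. At the first corner $z_1=z_0$, and at the third $\Gamma_1(z_1-z_3)=\Gamma_0u$. Hence $z_3$ increases by $\tau u$, where $\tau=1+\Gamma_3/\Gamma_1>0$. Similarly, $y_3$ decreases by $\tau v$. So $T$ is a translation of the coordinates, and the ray becomes a half-line. The same two steps apply with an additive parameter in place of $\zeta$, and with $cn^k$ on the right of \eqref{eq:asympt}.

In both cases, the proof of Theorem~\ref{thm:main}(i) shows that $F$ depends on $H$ on almost every level of $C$. This proves the theorem.
\end{proof}

\subsection{Real-Analytic Integrals of Four Vortices}
For four vortices, the same chain of lines also obstructs integrals that are defined only on the real phase space. On the sphere we write $C=|J|^2$.

\begin{theorem}\label{thm:real}
Consider four vortices on the sphere or in the plane, and suppose that three of the circulations have the same sign. Every real-analytic first integral $F$ on the real phase space that is invariant under orientation-preserving isometries satisfies $\d F\wedge\d H\wedge\d C=0$.
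\end{theorem}

We may assume that $\Gamma_1,\Gamma_2,\Gamma_3>0$. Let $X^0$ be the vector field of the planar three-vortex problem on $\{a\in\C^3\mid\sum\Gamma_ja_j=0\}$, let $H_3$ be its Hamiltonian, and put
\[
  I=\sum\Gamma_j|a_j|^2,\qquad Q=\sum\Gamma_ja_j^2.
\]
We use the classical phase portrait; see Synge~\cite{Sy} and Aref~\cite{Ar}. Modulo rotations, $E_0=\{H_3=0\}$ is a sphere with three punctures, the binary collisions, at which the integral $I$ tends to infinity. The critical points of $I$ are two equilateral minima and three nondegenerate saddles, one on each arc of collinear shapes. The saddles are hyperbolic periodic orbits in $E_0$.

Take a saddle with the largest critical value $I_*$, and label the vortices so that it lies on the arc $a_1<a_2<a_3$. The component $\Delta$ of $\{I>I_*\}$ around the collision of $1$ and $2$ is a punctured disc filled with closed orbits. Its boundary $\partial\Delta$ is a cycle of saddles and separatrices. We say that a function $G$ has \emph{weight two} if $G(e^{\rmi\theta}a)=e^{2\rmi\theta}G(a)$.

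\begin{lemma}\label{lem:coboundary}
There is no real-analytic function $G$ of weight two, defined near the preimage of $\partial\Delta$ in $E_0$, such that $X^0G=Q$.
\end{lemma}
\begin{proof}
Suppose that $G$ exists. Extend it homogeneously with degree four, and normalize $I=1$ instead of $H_3=0$. Let $a$ be a real configuration on the open arc from the saddle to the collision. After one period $t_1$ of its shape, it becomes $e^{\rmi\theta}a$. For $a$ near the saddle, this gives
\begin{equation}\label{eq:real-period}
  (e^{2\rmi\theta}-1)G(a)=\int_0^{t_1}Q\,dt.
\end{equation}

Near the saddle, $G$ extends holomorphically in $(z,y)=(a,\bar a)$, with $G(\zeta z,y/\zeta)=\zeta^2G(z,y)$. In the imaginary time $t=-\rmi\tau$, the equations \eqref{eq:plane} preserve real values of $z$ and $y$. Consider the real configurations with $z_1<z_2<z_3$, $y_1<y_2<y_3$, and $\sum\Gamma_jz_jy_j=1$, modulo $\zeta>0$. They form an open square with sides $Z_{12},Y_{23},Z_{23},Y_{12}$, and $H_3\to+\infty$ at its boundary.

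The saddle is the only critical point of $H_3$ in this square. Indeed, off the diagonal $z=y$ the $s_{jk}$ are local coordinates, subject to one affine relation. A critical point there would have $s_{12}=s_{23}=s_{13}$, whereas $s_{13}>s_{12}$. So the square is filled with closed orbits around a minimum. After one period $\tau_1$, the point $(a,a)$ becomes $(\zeta a,a/\zeta)$. For $a$ near the saddle, we get
\begin{equation}\label{eq:imag-period}
  (\zeta^2-1)G(a)=-\rmi\int_0^{\tau_1}Q\,d\tau.
\end{equation}
Eliminating $G$ from \eqref{eq:real-period} and \eqref{eq:imag-period} yields
\[
  (\zeta^2-1)\,\frac1{t_1}\int_0^{t_1}Q\,dt=-\rmi\,\frac{e^{2\rmi\theta}-1}{t_1}\int_0^{\tau_1}Q\,d\tau.
\]
Both sides are analytic in $a$, so this identity holds on the whole arc.

Let $a$ tend to the collision, so that $t_1\to0$. We have $Q(a)=1$, and
\[
  \dot Q=2\rmi\sum_{j<k}\Gamma_j\Gamma_k\frac{a_j-a_k}{\bar a_j-\bar a_k}
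\]
is bounded. Hence the mean of $Q$ on the left tends to $1$, and $(e^{2\rmi\theta}-1)/t_1$ stays bounded. By Lemma~\ref{lem:corner}, the orbit in imaginary time converges to the chain of four segments over the boundary of the square. So $\tau_1\to0$ and $Q$ stays bounded on it. By the computation leading to \eqref{eq:Tplane}, $\zeta\to\kappa^{\pm1}$, and $\kappa>1$ by \eqref{eq:kappa}. The left side thus has a nonzero limit, while the right side tends to zero. This is a contradiction.
\end{proof}

To pass from the lemma to the theorem, we use Moser's theorem~\cite{Mo}: near a hyperbolic fixed point with positive eigenvalues, an analytic area-preserving map is analytically conjugate to $(p,q)\mapsto(pe^{w(pq)},qe^{-w(pq)})$. Its proof by majorants gives analytic dependence on parameters. Every analytic invariant of this map is a function of $pq$. The use of local normal forms in such arguments is classical; see Kozlov~\cite{Ko}.

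\begin{proof}[Proof of Theorem~\ref{thm:real}]
On the sphere, use the moving frame in which $B=\Gamma_1x_1+\Gamma_2x_2+\Gamma_3x_3$ points to the north pole and $x_4$ lies on a fixed meridian, at polar angle $\chi$. Write the horizontal components of $x_1,x_2,x_3$ as $\delta a_1,\delta a_2,\delta a_3$. Fix $C$ so that $\chi=\chi_0+O(\delta^2)$ with $0<\chi_0<\pi$. In the time $t/\delta^2$, the shape dynamics is analytic in $(a,\delta)$ and takes the form
\[
  a_j'=X^0_j(a)+\delta^2\bigl(W_j(a)+\nu\bar a_j\bigr)+O(\delta^3).
\]
The field $W$ commutes with rotations of $a$; it comes from the curvature and from the local rigid rotation. The term $\nu\bar a_j$ is the strain induced by the fourth vortex. We have $\nu\ne0$, because the angular velocity $\Gamma_4/(2-2\cos\chi)$ about $x_4$ has nonzero derivative at $\chi_0$. In the plane, the same form holds when the origin is the center of vorticity of the three vortices and the fourth lies on the positive real axis.

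Up to a function of $\delta$, the energy is $H_3(a)+O(\delta^2)$. So we have energy levels $E_\delta=\{H_3+O(\delta^2)=0\}$, which fill an open set of shapes as $\delta$ and $\chi_0$ vary. Near the preimage of $\partial\Delta$, identify $E_\delta$ with $E_0$ by a dilation $\id+O(\delta^2)$. We obtain vector fields $X^\delta=X^0+\delta^2X^{(2)}+O(\delta^3)$ that preserve an analytic family of volume forms. Since the identification changes $X^{(2)}I$ only by a derivative along $X^0$, its Fourier component of weight two is
\begin{equation}\label{eq:weight}
  [X^{(2)}I]_2=\bar\nu Q+X^0G_0,
\end{equation}
with $G_0$ analytic and of weight two.

Suppose that $\d F\wedge\d H\wedge\d C\not\equiv0$. For some $\chi_0$ and an interval of small $\delta$, the function $F$ is then nonconstant on this connected part of $E_\delta$.

Each saddle in $\partial\Delta$ continues to a hyperbolic periodic orbit of $X^\delta$. Moser's invariant $pq$ gives a first integral
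\[
  \Phi^\delta=\Phi_0+\delta\Phi_1+\delta^2\Phi_2+\cdots
\]
in a fixed neighborhood of that orbit, and every analytic first integral there depends on $\Phi^\delta$. In particular, $\Phi_0=f(I)$ with $f'\ne0$, and $\Phi_1$ is a function of $I$ because $X^0\Phi_1=0$. At order $\delta^2$, we find that $G_1=-[\Phi_2]_2/f'(I)$ satisfies $X^0G_1=[X^{(2)}I]_2$.

Extend $\Phi^\delta$ by the flow along a separatrix in $\partial\Delta$, until it overlaps with the integral $\tilde\Phi^\delta$ of the next saddle, which may be the same saddle. Both are functionally dependent with the nonconstant function $F$. Hence $\d\Phi^\delta\wedge\d\tilde\Phi^\delta=0$ for $\delta$ in an interval, and by analyticity for all small $\delta$. The component of weight two of the coefficient of $\delta^2$ gives $\d I\wedge\d(G_1-\tilde G_1)=0$. So $G_1-\tilde G_1$ is invariant under rotations. As it has weight two, it vanishes. The functions $G_1$ therefore fit together near the whole cycle. By \eqref{eq:weight}, $G=(G_1-G_0)/\bar\nu$ contradicts Lemma~\ref{lem:coboundary}.
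\end{proof}

\section{Conclusion and Outlook}
\subsection{Conclusion}
At infinite energy, the complex trajectories of the vortices become chains of lines in the collision set. A chain involving three vortices produces a twist map, and this map already suffices to exclude all further meromorphic invariants of $N$ vortices. As a result, the meromorphically integrable cases on the sphere are exactly those explained by the rotational symmetry. The same chain yields non-integrability in the plane, with one family of exceptions, and real-analytic non-integrability for four vortices of which three have the same sign.

\subsection{Outlook}
Three questions are not settled here.

Theorems~\ref{thm:main} and \ref{thm:plane} do not exclude real-analytic integrals that fail to extend to the complex phase space. It would be interesting to extend Theorem~\ref{thm:real} to $N\ge5$ and to two vortices of each sign.

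We have not proved that real separatrices split. Whether the real dynamics has positive topological entropy for all circulations remains open.

In the plane, a neutral pair escapes along a straight line, so the passage of Appendix~\ref{app:neutral} is not available. This is why the circulations $(a,b,-a,-b)$ are missing from Theorem~\ref{thm:plane}. We do not expect them to be integrable.

\appendix
\numberwithin{equation}{section}

\section{Proof of Proposition~\ref{prop:criterion}}\label{app:criterion}
The fixed point $a_\eps$ exists because $(g_0-\id)/\eps$ converges to $X_0$. Translate it to $0$, and rescale so that the closed unit ball lies in $U$. Write $g=g_0$ and $Dg(0)=\id+\eps\Lambda$. The constants $c,C>0$ below do not depend on $\eps$ or $k$.

Suppose that $Z$ is a proper invariant analytic subset containing $0$. Define the order of $Z$ at a point to be the least order of vanishing of a holomorphic germ that vanishes on $Z$. It is preserved by the $g_j$. Let $m$ be the order at $0$, and let $Z'$ be the set of points of order at least $m$. Take a germ of order $m$ at $0$ that vanishes on $Z$. One of its derivatives of order $m-1$ has nonzero differential at $0$, and it vanishes on $Z'$. So the space of linear forms $\ell$ with
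\begin{equation}\label{eq:tangent}
  \ell(v)=O(|v|^2)\qquad\text{as }v\to0\text{ in }Z'
\end{equation}
is nonzero. It is invariant under $Dg(0)$, and hence contains a form $\ell$ of norm one with $\ell\circ\Lambda=\alpha\ell$. The hypotheses give $|\alpha|\ge c$, and $|\ell(g_j(0))|\ge c|\eps|$ for some $j\ge1$. With this $j$, define
\[
  h_0=g_j,\qquad h_{k+1}=h_k^{-1}\circ g\circ h_k\circ g^{-1},\qquad v_k=h_k(0).
\]

We claim that $h_k$ is defined on the ball of radius $r_k=4^{-k}$, and that $|h_k-\id|\le e_k=(C|\eps|)^{k+1}$ there. Write $g=\id+\psi$ and $h_k=\id+\phi$. Then $\psi(0)=0$ and $D\psi=O(\eps)$. By the Cauchy estimates, $D\phi=O(e_k/r_k)$ on the ball of radius $r_k/2$, and this is small. For $|x|\le r_{k+1}$ and $x'=g^{-1}(x)$, we have $|x'-x|=O(\eps r_k)$ and
\[
  g(h_k(x'))-h_k(x)=\bigl(\phi(x')-\phi(x)\bigr)+\bigl(\psi(x'+\phi(x'))-\psi(x')\bigr)=O(\eps e_k).
\]
Applying $h_k^{-1}$, which has Lipschitz constant at most $2$ here, proves the claim by induction. In particular, $v_k\in Z'$ and $|v_k|\le e_k$.

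The identity $h_k(v_{k+1})-h_k(0)=g(v_k)-v_k$ now gives
\[
  v_{k+1}=\eps\Lambda v_k+O(\eps\,4^ke_k^2).
\]
Applying $\ell$, we obtain
\[
  \frac{\ell(v_{k+1})}{(\eps\alpha)^{k+1}}-\frac{\ell(v_k)}{(\eps\alpha)^k}
  =O\bigl(\eps^2(4C^2|\eps|/c)^k\bigr).
\]
For small $\eps$, the sum of these errors is $O(\eps^2)$, while $|\ell(v_0)|\ge c|\eps|$. Hence $|\ell(v_k)|\ge\frac12(c|\eps|)^{k+1}$ for all $k$. But $|v_k|^2\le(C^2|\eps|^2)^{k+1}$. If $C^2|\eps|<c$, this contradicts \eqref{eq:tangent} as $k\to\infty$.

Finally, a nonconstant invariant meromorphic function would have an invariant level hypersurface through $a_\eps$. \qed

\section{Neutral Pairs}\label{app:neutral}
Let $(i,j)$ be $(1,2)$ or $(2,3)$, and suppose that $\Gamma_i=-\Gamma_j=\gamma$. We justify the passage between $Z_{ij}$ and $Y_{ij}$, and prove Proposition~\ref{prop:holonomy}(i) for $\Gamma_0=0$.

\subsection{Equations near Infinity}
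Let $e$ be the position of the third vortex among $x_1,x_2,x_3$, and put
\[
  A=\gamma(x_i-x_j),\quad X=\tfrac12(x_i+x_j),\quad s=s_{ij},\quad u=e\cdot X,\quad v=e\cdot(A\times X).
\]
Then $A\cdot A=\gamma^2s$, $A\cdot X=0$, and $X\cdot X=1-s/4$. It follows that
\begin{equation}\label{eq:conic}
  v^2=\bigl(\gamma^2s-(e\cdot A)^2\bigr)\Bigl(1-\frac s4\Bigr)-\gamma^2su^2,
  \qquad
  X=\frac{u\bigl(\gamma^2se-(e\cdot A)A\bigr)+v\,e\times A}{\gamma^2s-(e\cdot A)^2}.
\end{equation}
Let $\xi$ denote $A$ together with the vortices $x_k$, $k\ne i,j$. We work near a value of $\xi$ at which $A$ is nilpotent and its eigenline is not an eigenline of any $x_k$. This means that $A\cdot x_k\ne0$. For $s=0$, the two lines are $v=\pm\rmi\,e\cdot A$, and $u$ is a coordinate on each.

Consider the region where $|u|$ is at least a large constant $R$ and $su^2$ is bounded. There $v$ and $A\times X$ are bounded, and $X=uA/(e\cdot A)+O(1)$. Hence both $s_{ik}$ and $s_{jk}$ equal $-2u\,(A\cdot x_k)/(e\cdot A)+O(1)$. Since $m_{ik}=-m_{jk}$, the energy relation becomes
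\[
  s=\delta(\xi)^2\bigl(1+O(1/u)\bigr),\qquad
  \delta(\xi)^2=\text{const}\cdot\Bigl(\eps\prod_{k<l,\ k,l\notin\{i,j\}}s_{kl}^{-m_{kl}}\Bigr)^{1/m_{ij}}.
\]
The constant has modulus one. It comes from the branches of $\log(s_{ik}/s_{jk})$, and so it is the same along the ray.

We also have $x_i/s_{ik}-x_j/s_{jk}=O(1/u)$. So \eqref{eq:vortex} gives
\[
  \dot\xi=\Xi(\xi)+O(1/u),
\]
where $\Xi$ fixes $A$ and moves the other vortices as if the pair were absent. From $\dot X=A\times X/s+O(1)$ we get $\dot u=v/s+O(u)$ and $\dot v=-\gamma^2u+O(1)$. Let $\delta_0$ be the initial value of $\delta$, and set $U=\gamma\delta_0u$ and $t=\delta_0\tau/\gamma$. Along paths of bounded length in $\tau$, we obtain
\begin{equation}\label{eq:oscillator}
  \frac{dU}{d\tau}=v\bigl(1+O(1/u)\bigr)+O(\delta_0),\qquad
  \frac{dv}{d\tau}=-U+O(\delta_0),\qquad
  \frac{d\xi}{d\tau}=\frac{\delta_0}\gamma\bigl(\Xi+O(1/u)\bigr).
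\end{equation}

\subsection{The Passage and the Loop}
Fix a small $r>0$. For $|U|\le r$, the value of $v$ is close to $\pm\rmi\,e\cdot A$ by \eqref{eq:conic}, so $U$ can serve as the independent variable. Thus we can go from $u=R$ to $|U|=r$, along the real $u$-axis, in bounded $\tau$. Where $U$ is bounded away from zero, \eqref{eq:oscillator} converges to the harmonic oscillator
\[
  U'=v,\qquad v'=-U,\qquad U^2+v^2=-(e\cdot A)^2.
\]

Follow the oscillator towards one of the branch points $U=\pm\rmi\,e\cdot A$, avoiding $U=0$. Go around the branch point once, and return to $u=R$ along the same path. Then $v$ has changed sign, and $\xi$ has changed by $O(\delta_0)$. So the trajectory has passed from one line to the other. The path does not wind around $u=0$, and $s_{ik}/u$ and $s_{jk}/u$ stay close to nonzero constants. Hence the final branches of the logarithms do not depend on $\eps$.

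Now let $(i,j)=(1,2)$, and follow the oscillator through a full period $2\pi$ instead. Choose the path in $\tau$ to pass above one zero of $U$ and below the next. Then $U$ has winding number zero, and all the logarithms return to their branches. By \eqref{eq:oscillator}, $\xi$ changes by $(2\pi\delta/\gamma)\,\Xi+o(\delta)$. Here $N=4$, so $\delta$ is a constant multiple of $\eps^{1/2}K$, and $\Xi$ is a nonzero constant multiple of $X_{\log K}$. The passages from and to $\Sigma_\eps$ conjugate this map by $\id+o(1)$. This proves Proposition~\ref{prop:holonomy}(i) for $\Gamma_0=0$. \qed

\end{document}
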